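\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\P{\mathbb P}
\def\E{\mathbb E}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{Ornstein--Zernike asymptotics for point-to-point connection probabilities in near-critical percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For bond percolation on $\Z^d$ at a fixed $p<p_c$, connection probabilities obey the Ornstein--Zernike law. We show that this law holds uniformly up to $p_c$, in every dimension $d\ge2$ and every direction, with an amplitude and an error term controlled by a fixed power of the correlation length $\xi$. Uniform control was previously available only for $d=2$ and in high dimensions.

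Up to distance $\xi^C$ we adapt an idea of van den Berg and Don: a topological fact writes the target point as a sum of a bounded number of increments of a path, and these are glued by the FKG inequality. Beyond that distance we use a renewal structure, for which we prove a mass gap polynomial in $1/\xi$.

The proof also gives polynomial upper and lower bounds on the curvature of the Wulff shape.
\end{abstract}

\section{Introduction and statement of the main results}

Let $\P_p$ be Bernoulli bond percolation on $\Z^d$, $d\ge2$, with critical point $p_c$, and write $\tau_p(x)=\P_p(0\leftrightarrow x)$. For $p<p_c$ the decay rate
\[
N_p(x)=-\lim_{n\to\infty}\frac1n\log\tau_p(\lfloor nx\rfloor)
\]
is a norm on $\R^d$. The correlation length $\xi=\xi(p)=1/N_p(e_1)$ is continuous in $p$ and tends to infinity as $p\uparrow p_c$; see \cite{A90} and \cite[Chapter 6]{G99}. We write $|x|$ for the Euclidean norm and put
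\[
L=2+\xi,\qquad \Psi_p(x)=\tau_p(x)\,|x|^{(d-1)/2}\,e^{N_p(x)}.
\]
The Ornstein--Zernike law says that, for fixed $p$, $\Psi_p(x)$ has a positive limit along each direction. Our main theorem controls $\Psi_p$ as $p$ approaches $p_c$.

\begin{thm}\label{main}
There is a constant $C=C(d)$ with the following property. For every $p\in[p_c/2,p_c)$ there is a function $A_p$ on the unit sphere, with values in $[L^{-C},L^C]$, such that for all $x\in\Z^d\setminus\{0\}$,
\begin{equation}\label{eq-main}
L^{-C}\le\Psi_p(x)\le L^C
\qquad\text{and}\qquad
\bigl|\Psi_p(x)-A_p(x/|x|)\bigr|\le \frac{L^C}{|x|^{1/8}}.
\end{equation}
\end{thm}

We first explain in which dimensions this is new. For fixed $p$, the law was proved along the axes by Campanino, Chayes and Chayes \cite{CCC91}, and in all directions by Campanino and Ioffe \cite{CI02}. These proofs use local modifications in boxes larger than $\xi$, whose cost is exponential in a power of $\xi$.

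Versions that are uniform in $p$, and sharper than \eqref{eq-main}, were obtained by D'Alimonte and Manolescu \cite{DM25} for $d=2$ and by Liu and Slade \cite{LS26} for $d\ge15$. They rely on Russo--Seymour--Welsh theory and on the lace expansion respectively, and neither tool is available for $3\le d\le6$. As far as we know, for $3\le d\le14$ neither inequality for $\Psi_p$ in \eqref{eq-main} was known, nor was it known that the Ornstein--Zernike regime begins at a distance polynomial in $\xi$.

\medskip
One consequence is a lower bound whose prefactor does not involve $p$.

\begin{cor}\label{cor}
There are $c,C>0$, depending only on $d$, such that for all $p\in[p_c/2,p_c)$ and $x\in\Z^d\setminus\{0\}$,
\[
c\,|x|^{-C}e^{-N_p(x)}\le\tau_p(x)\le e^{-N_p(x)}.
\]
\end{cor}

\noindent
The upper bound is standard. If $|x|\ge\xi(p)$, then $L\le3|x|$ and the lower bound follows from \eqref{eq-main}. If $|x|\le\xi(p_c/2)$, it follows by opening a shortest path. In the remaining case choose $p'\in[p_c/2,p]$ with $\xi(p')=|x|$. Then $\tau_p(x)\ge\tau_{p'}(x)$ and $N_{p'}(x)\le\sqrt d$, so the first case, applied at $p'$, suffices.

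Along the axes, Corollary \ref{cor} is classical \cite[Theorem 6.44]{G99}. For general directions and fixed $p$, a bound of this form was first proved by Alexander \cite{A90}, for $d=2,3$. Letting $p\uparrow p_c$ gives a power-law lower bound at criticality. Such a bound is the subject of the paper that motivated ours: van den Berg and Don \cite{BD20} prove $\tau_{p_c}(x)\ge c|x|^{-d^2}$ for site percolation. We do not improve their exponent.

Our second result concerns the Wulff shape
\[
W_p=\{h\in\R^d:\ h\cdot z\le N_p(z)\text{ for all }z\in\R^d\}.
\]
By \cite{CI02} its boundary is analytic and has positive curvature. We make this quantitative.

\begin{thm}\label{wulff}
There is a $C=C(d)$ such that, for all $p\in[p_c/2,p_c)$, all principal curvatures of $\partial W_p$ lie in $[L^{-C},L^C]$.
\end{thm}

\noindent{\bf Remarks:}

(i) Powers of $\xi$ are expected in \eqref{eq-main}: scaling theory predicts $A_p\approx\xi^{(3-d)/2-\eta}$, with $\eta$ the anomalous dimension. We do not identify this exponent. Nor do we show that the asymptotics set in at distance of order $\xi$, as they should.

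(ii) The restriction $p\ge p_c/2$ only serves to make the cost of opening an edge uniform.

\subsection{Main ideas in the proof of Theorem \ref{main}}

The argument of \cite{BD20} runs as follows. The points that are cheap to reach from $0$ contain continuous curves. By Brouwer's theorem, every point of a box is, up to a bounded error, a sum of $d$ points on reflections of these curves. The FKG inequality then glues the $d$ connections. The loss is polynomial because the number of pieces is bounded.

Below $p_c$, using this once per correlation length would lose a power of $\xi$ each time, and so give the wrong exponential rate. We instead apply the idea to the increments of an open path from $0$ to $2x$. By the Borsuk--Ulam theorem, $d$ cuts suffice to divide the path into two families of pieces, each with total displacement $x$. The BK and FKG inequalities then give $\tau_p(2x)\le(L|x|)^C\tau_p(x)^2$, and these errors are summable over dyadic scales. This proves \eqref{eq-main} for $|x|\le L^C$. The cutting lemma goes back to Hobby and Rice \cite{HR65}. It was used for doubling inequalities in periodic media by Burago \cite{B92} and by Tran and Yu \cite{TY}. Alexander \cite{A90} rearranged paths in a related way in $d=2,3$.

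For larger $|x|$ we follow \cite{CCC91,CI02} in cutting the cluster at `break points', which produces a random walk. The task is to show that its steps have size at most $L^C$. We cannot create break points by local modifications, so we proceed in two stages. First, since every finite cluster has a lowest and a highest vertex, a comparison of generating functions shows that the {\em mean} step is at most $L^C$. Second, a long stretch without break points is split, along a spanning tree, into edge-disjoint stretches of polynomial length. By the bound on the mean, each of these has small weight, and the BK inequality gives an exponential tail.

The joining of clusters at extreme vertices is borrowed from Klarner \cite{K67}, and the generating function argument is modelled on Kesten's \cite{K63} for self-avoiding bridges.

\section{Proof of Theorem \ref{main}}

\subsection{Reformulation of Theorem \ref{main}}

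Fix $p\in[p_c/2,p_c)$ and drop it from the notation. Constants $c,C$, and those implied by $O(\cdot)$, depend only on $d$ and may change from line to line. Since $L\ge2$, constant factors can be absorbed into $L^C$. We split the theorem into two statements.

\begin{prop}\label{far}
There are a constant $C_0$ and a function $A$ on the unit sphere, with values in $[L^{-C},L^C]$, such that $|\Psi(x)-A(x/|x|)|\le L^C|x|^{-1/8}$ whenever $|x|\ge L^{C_0}$.
\end{prop}

\begin{prop}\label{near}
For all $x\in\Z^d\setminus\{0\}$ we have $\tau(x)\ge(L|x|)^{-C}e^{-N(x)}$.
\end{prop}

Sections \ref{s-prel}--\ref{s-walk} prove Proposition \ref{far} and Theorem \ref{wulff}. Section \ref{s-top} proves Proposition \ref{near}.

\subsection{Preliminaries}\label{s-prel}

All clusters are almost surely finite, and $C(0)$ denotes that of the origin. Both $p$ and $1-p$ are at least $c$, and $\tau(ne_1)\ge p^n$ gives $\xi\ge c$. By FKG, $\tau(x+y)\ge\tau(x)\tau(y)$. Together with lattice symmetry this gives
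\begin{equation}\label{eq-norm}
\tau(x)\le e^{-N(x)},\qquad \frac{|x|}{\sqrt d\,\xi}\le N(x)\le\frac{\sqrt d\,|x|}{\xi}.
\end{equation}
Hence, for $\rho\ge1$,
\begin{equation}\label{eq-sums}
\sum_{z\in\Z^d}e^{-N(z)/4}\le L^C,\qquad V(\rho):=\#\{z\in\Z^d:N(z)\le\rho\}\le(L\rho)^C.
\end{equation}
We use the BK inequality \cite[Section 2.3]{G99}: the probability that several increasing events are witnessed by disjoint finite sets of open edges is at most the product of their probabilities.

Until the end of Section \ref{s-walk}, fix $h\in\partial W$. By symmetry we may assume $h_1\ge\dots\ge h_d\ge0$. We call $H(z)=h\cdot z$ the {\em height} of $z$. Then $|H|\le N$, and $H(u)=N(u)$ for some $u\in\R^d\setminus\{0\}$. It follows that
\[
\frac1{d\xi}\le h_1\le\frac1\xi\le C,\qquad \tau(z)e^{H(z)}\le1 .
\]
Along an edge the height changes by at most $h_1$. For $0\le\lambda<1$ put
\[
Z(\lambda)=\sum_z\tau(z)e^{\lambda H(z)}<\infty.
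\]

Let $D_\rho(b)$ be the event that $0\leftrightarrow b$ and that $C(0)$ contains a vertex $a$ satisfying
\[
H(a)\le0,\ N(a)>\rho\qquad\text{or}\qquad H(a)\ge H(b),\ N(a-b)>\rho .
\]
This event is increasing. The first lemma shows that it is costly.

\begin{lem}\label{detour}
Let $\rho>0$.
\begin{enumerate}[(a)]
\item For $0\le\lambda<1$, \ $\sum_b\P(D_\rho(b))e^{\lambda H(b)}\le L^Ce^{-\rho/4}Z(\lambda)$.
\item There is a constant $C_1$ such that, for $t\ge2$ and $M=(Lt)^{C_1}$,
\[
\sum_{b:H(b)\le t}\tau(b)e^{H(b)}\le M,\qquad
\sum_{b:H(b)\le t}\P(D_\rho(b))e^{H(b)}\le Me^{-\rho/8},
\]
and $\P(D_\rho(b))e^{H(b)}\le Me^{-\rho/8}$ for every $b\in\Z^d$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Lemma \ref{detour}]
The lattice symmetry $y\mapsto b-y$ exchanges the two alternatives in $D_\rho(b)$, so we consider the first. If $0,a,b$ are in one cluster, some vertex $z$ is joined to them by three edge-disjoint open paths. Since $H(a)\le0$, we have $H(z)\le\min\{N(z),N(z-a)\}$. Also $N(z)+N(z-a)\ge N(a)>\rho$. So for $0\le\lambda\le1$,
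\[
\tau(z)e^{\lambda H(z)}\tau(z-a)\le e^{-\max\{N(z),N(z-a)\}}\le e^{-\rho/4}e^{-N(z)/4}e^{-N(z-a)/4}.
\]
Summing over $a$ and $z$, BK and \eqref{eq-sums} give
\[
\P(D_\rho(b))e^{\lambda H(b)}\le L^Ce^{-\rho/4}\sum_ze^{-N(z)/4}\,\tau(b-z)e^{\lambda H(b-z)} .
\]
Summing over $b$ proves (a). Taking $\lambda=1$ gives $\P(D_\rho(b))e^{H(b)}\le L^Ce^{-\rho/4}$.

The last quantity is also at most $e^{H(b)-N(b)}$, hence at most the geometric mean of the two bounds. Part (b) now follows from
\[
\sum_{b:H(b)\le t}e^{(H(b)-N(b))/2}\le V(2t)+\sum_be^{-N(b)/4}\le(Lt)^C.\qedhere
\]
\end{proof}

\subsection{Break points and their properties}

Order $\Z^d$ lexicographically by $(H(z),z_1,\dots,z_d)$, and denote this order by $\prec$. It is total and translation invariant, and
\[
0\prec e_j\prec e_1\qquad(2\le j\le d).
\]
In particular $e_1$ is the largest of the vectors $\pm e_j$. An {\em animal} is a finite connected subgraph $T$ of $\Z^d$. Let $w(T)$ be the probability that $T$ is an open cluster. The {\em span} of $T$ is $\max T-\min T+e_1$; it has height at least $h_1$.

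\begin{defn}
A vertex $v$ of an animal $T$ is a {\em break point} of $T$ if $v+e_1\in T$ and no vertex $u$ of $T$ satisfies $v\prec u\prec v+e_1$. An animal without break points is {\em irreducible}.
\end{defn}

Let $v$ be a break point, and let $u\preceq v\prec u'$ be vertices of $T$. Then $u'-u\succeq e_1$, with equality only if $(u,u')=(v,v+e_1)$. So $\{v,v+e_1\}$ is the only lattice edge between the vertices of $T$ up to $v$ and those after $v$. This has two consequences.

First, break points pass to subanimals:
\begin{equation}\label{eq-mono}
\begin{gathered}
\text{if an animal $T'\subset T$ contains vertices $a\preceq v\prec b$,}\\
\text{then $v$ is a break point of $T'$.}
\end{gathered}
\end{equation}
Second, deleting the edge $\{v,v+e_1\}$ splits $T$ into two animals $T^-$ and $T^+$, and
\begin{equation}\label{eq-fact}
w(T)=\beta\,w(T^-)\,w(T^+),\qquad\beta:=p/(1-p)^2 .
\end{equation}
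Conversely, any two animals with $\min T^+=\max T^-+e_1$ can be joined in this way. The break points of the result are $\max T^-$ and those of $T^-$ and $T^+$. Thus every animal is, in a unique way, a concatenation of irreducible ones, and spans add under concatenation.

Let $F(y)$ be the sum of $\beta w(T)$ over irreducible animals with $\min T=0$ and span $y$. Let $G=\sum_{k\ge0}F^{*k}$. By \eqref{eq-fact}, for $y\ne0$,
\begin{equation}\label{eq-G}
G(y)=\beta\,\P\bigl(\min C(0)=0,\ \max C(0)=y-e_1\bigr)\le\beta\,\tau(y-e_1).
\end{equation}

\begin{lem}\label{mean}
The function $Q(y)=F(y)e^{H(y)}$ is a probability distribution. If $Y$ has law $Q$, then $\E H(Y)\le L^C$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{mean}]
For $t>0$, let $\sigma$ be the sum of $\tau(z)e^{H(z)}$ over $z$ with $t\le H(z)<t+h_1$. We claim that $\sigma\ge1$. Take $u\neq0$ with $H(u)=N(u)$ and put $x_n=\lfloor nu\rfloor$, so that $\tau(x_n)e^{H(x_n)}=e^{o(n)}$. Cut an open self-avoiding path from $0$ to $x_n$ each time its height has first risen by at least $t$ since the previous cut. At least $k_n=\lfloor H(x_n)/(t+h_1)\rfloor$ cuts can be made. BK gives $\tau(x_n)e^{H(x_n)}\le\sigma^{k_n}$, which proves the claim.

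Applying the claim with $t=jh_1$ gives $Z(\lambda)\ge\sum_{j\ge1}e^{-(1-\lambda)(j+1)h_1}$. Hence
\begin{equation}\label{eq-Z}
\liminf_{\lambda\uparrow1}\,(1-\lambda)Z(\lambda)\ge1/h_1\ge c.
\end{equation}

Choose $\rho=C\log L\geq 1$ such that the bound in Lemma \ref{detour}(a) is at most $Z(\lambda)/2$. Suppose that $0\leftrightarrow b$ and that $D_\rho(b)$ fails. Then $a=\min C(0)$ and $a'=\max C(0)$ satisfy $N(a)\le\rho$ and $N(a'-b)\le\rho$, and $y=a'-a+e_1$ satisfies $H(y)\ge H(b)$. By \eqref{eq-G}, given values of $a,a'$ occur with probability at most $G(y)/\beta$. Each $y$ comes from at most $V(\rho)^2$ triples $(a,a',b)$. Therefore
\[
Z(\lambda)\le L^C\sum_yG(y)e^{\lambda H(y)}=L^C\sum_{k\ge0}\varphi(\lambda)^k,
\qquad\varphi(\lambda):=\sum_yF(y)e^{\lambda H(y)} .
\]
The series is finite for $\lambda<1$, by \eqref{eq-G}. So $0<1-\varphi(\lambda)\le L^C/Z(\lambda)$. By \eqref{eq-Z} and monotone convergence, $\varphi(1)=1$. By Fatou's lemma and \eqref{eq-Z},
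\[
\E H(Y)\le\liminf_{\lambda\uparrow1}\frac{1-\varphi(\lambda)}{1-\lambda}\le L^C.\qedhere
\]
\end{proof}

\subsection{Long stretches without break points}

We introduce two scales. For $\ell\ge2$ put
\[
M=(2L\ell)^{C_1},\qquad r=K\log(L\ell),\qquad I=\{b\in\Z^d:\ell\le H(b)\le2\ell\}.
\]
Here $K=K(d)$ is chosen so large that, for all $\ell\ge2$, we have $r>\max\{1,h_1\}$ and
\begin{equation}\label{eq-eps}
\varepsilon:=M\sum_{k\ge1}(8M)^{4k}e^{-kr/8}\le\frac18 .
\end{equation}
Let $E(b)$ be the increasing event that some open animal contains $0$ and $b$ and has no break point $v$ with $2r\le H(v)\le H(b)-2r$.

\begin{lem}\label{window}
There is a constant $C_2$ such that, for $\ell=L^{C_2}$, we have $\ell\ge8r$ and
\[
\sum_{b\in I}\P(E(b))e^{H(b)}\le\frac14 .
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{window}]
Take $C_2$ large enough that $\ell\ge8r$. By Lemma \ref{detour}(b) and \eqref{eq-eps}, the events $D_r(b)$ contribute at most $1/8$ to the sum.

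On $E(b)\setminus D_r(b)$, the vertices $a=\min C(0)$ and $a'=\max C(0)$ satisfy $N(a)\le r$ and $N(a'-b)\le r$. By \eqref{eq-mono}, $C(0)$ has no break point with height in $[2r,H(b)-2r]$. Let $v_1\prec\dots\prec v_{k-1}$ be its break points, and put $v_0=a-e_1$ and $v_k=a'$. The spans of its irreducible pieces are $v_i-v_{i-1}$, and
\[
-2r\le H(v_0)<0,\qquad H(b)\le H(v_k)\le H(b)+r .
\]
Let $j$ be the last index with $H(v_j)<2r$. Then $j<k$ and $H(v_{j+1})>H(b)-2r$. So piece $j+1$ has a span of height at least $\ell-4r\ge\ell/2$. Since every span has height at least $h_1$, at most $4r/h_1$ pieces precede it and at most $3r/h_1$ follow it.

Each animal with minimum $0$ equals $C(0)-a$ for at most $V(r)^2$ such pairs $(C(0),b)$. Moreover $H(b)\le H(v_k-v_0)$. By \eqref{eq-fact}, Lemma \ref{mean} and Markov's inequality,
\[
\sum_{b\in I}\P\bigl(E(b)\setminus D_r(b)\bigr)e^{H(b)}
\le\frac{V(r)^2}{\beta}\Bigl(\frac{4r}{h_1}+1\Bigr)^2\P\bigl(H(Y)\ge\ell/2\bigr)\le\frac{(Lr)^C}{\ell}.
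\]
The last constant $C$ does not depend on $C_2$, and $r=K(1+C_2)\log L$. So the right side is at most $1/8$, for all $L\ge2$, once $C_2$ is large.
\end{proof}

Fix this value of $\ell$. For $z\succeq0$, let $J(z)$ be the probability that $0\leftrightarrow z$ and that $C(0)$ has no break point $v$ with $0\preceq v\prec z$. For $z\prec0$, put $J(z)=0$. The next lemma is the polynomial mass gap.

\begin{lem}\label{gap}
For all $z\in\Z^d$, \ $J(z)e^{H(z)}\le4\exp(-|z|/L^C)$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{gap}]
Let $z\succeq0$ and $n=\lfloor H(z)/(2\ell)\rfloor$. We will show that
\begin{equation}\label{eq-gap}
J(z)e^{H(z)}\le2^{1-n}.
\end{equation}
This suffices. Indeed, if $H(z)\ge N(z)/2$, combine \eqref{eq-gap} with \eqref{eq-norm}. Otherwise use $J(z)e^{H(z)}\le e^{-N(z)/2}$.

Suppose that the event defining $J(z)$ occurs. Take a spanning tree of $C(0)$, and let $\gamma$ be its path from $0$ to $z$. Put $c_0=0$. For $1\le i\le n$, let $c_i$ be the first vertex of $\gamma$ after $c_{i-1}$ with $H(c_i)\ge H(c_{i-1})+\ell$. Since $h_1\le\ell$, these vertices exist, $c_i-c_{i-1}\in I$, and $H(c_n)\le H(z)$. Put $c_{n+1}=z$.

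Split the tree into edge-disjoint subtrees $T_1,\dots,T_{n+1}$, where $T_i$ consists of the part of $\gamma$ from $c_{i-1}$ to $c_i$ and the branches attached to it. (A branch attached at a cut vertex is given to one of the two adjacent subtrees.) Together these cover all vertices of $C(0)$.

Let $o_i$ be the largest distance from the height of a vertex of $T_i$ to the interval $[H(c_{i-1}),H(c_i)]$. Put $k_i=0$ if $o_i\le r$. Otherwise define $k_i\ge1$ by $k_ir<o_i\le(k_i+1)r$. In the latter case, $T_i$ witnesses the translate by $c_{i-1}$ of $D_{k_ir}(c_i-c_{i-1})$.

Call an index $i\le n$ with $k_i=0$ {\em shaded} if $|i-j|\le k_j+1$ for some $j$ with $k_j\ge1$, and call it {\em clear} otherwise. The number $s$ of shaded indices satisfies
\begin{equation}\label{eq-shade}
s\le4\sum_{j=1}^{n+1}k_j .
\end{equation}

We claim that if $i$ is clear, then $T_i$ witnesses the translate of $E(c_i-c_{i-1})$. If not, $T_i$ has a break point $v$ with
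\[
H(c_{i-1})+2r\le H(v)\le H(c_i)-2r .
\]
As $0\prec v\prec z$, the vertex $v$ is not a break point of $C(0)$. So there is a vertex $u$ with $v\prec u\prec v+e_1$ in some $T_j$, $j\ne i$. Since $h_1<r$,
\[
H(c_{i-1})+r<H(u)<H(c_i)-r .
\]
This is impossible if $k_j=0$. If $k_j\ge1$, then at least $k_j+1$ indices lie strictly between $i$ and $j$. The height intervals of $i$ and $j$ are then at distance at least $(k_j+1)\ell\ge o_j$, which is again impossible. This proves the claim.

Now sum over $c_1,\dots,c_n$, over the values $k_i$, and over the labels `clear' and `shaded', and apply BK to the witnesses $T_i$. For a shaded index, and for $i=n+1$ when $k_{n+1}=0$, we use only the event $c_{i-1}\leftrightarrow c_i$. Write $e^{H(z)}=\prod_ie^{H(c_i-c_{i-1})}$. Multiply each term by $(8M)^{4\sum_j k_j-s}$, which is at least $1$ by \eqref{eq-shade}, and then drop all constraints linking different indices.

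By Lemmas \ref{detour}(b) and \ref{window}, each index $i\le n$ contributes at most
\[
\underbrace{1/4}_{\text{clear}}+\underbrace{M/(8M)}_{\text{shaded}}+\underbrace{\varepsilon}_{k_i\ge1}\le\frac12 .
\]
The increment of the last index is determined by the others, and this index contributes at most $1+\varepsilon\le2$. This proves \eqref{eq-gap}.
\end{proof}

\subsection{Random walk representation}\label{s-walk}

Let $X_k$ be the random walk started at $0$ with step law $Q$, and put
\[
U(y)=G(y)e^{H(y)}=\sum_{k\ge0}\P(X_k=y).
\]
The height of the walk increases strictly, so $U\le1$. Define
\begin{align*}
J^-(u)&=\P\bigl(\max C(0)=u,\ C(0)\text{ has no break point}\succeq0\bigr),\\
J^+(v)&=\P\bigl(\min C(0)=0,\ v\in C(0),\ C(0)\text{ has no break point}\prec v\bigr),\\
B(y)&=\beta\,e^{H(y)}\sum_{u+v+e_1=y}J^-(u)J^+(v).
\end{align*}
For $x\succ0$, cut the cluster containing $0$ and $x$ at its first and last break points $v$ with $0\preceq v\prec x$, if there are any. By \eqref{eq-fact},
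\begin{equation}\label{eq-OZ}
\tau(x)e^{H(x)}=J(x)e^{H(x)}+\sum_yB(y)\,U(x-y).
\end{equation}
We have $J^\pm\le J$ and $F(y)\le\beta J(y-e_1)$. So by Lemma \ref{gap} there is an $R=L^C$ with
\begin{equation}\label{eq-tail}
J(y)e^{H(y)},\ Q(y),\ B(y)\ \le\ Re^{-|y|/R}\qquad(y\in\Z^d).
\end{equation}
Single-vertex clusters show that $B(e_1)\ge c$.

The following animals are irreducible: the vertex $0$; the edge $\{0,e_j\}$ for $j\ge2$; and the union of the edges $\{0,e_1\}$ and $\{0,e_2\}$. Hence $Q(e_1)\ge c$ and $Q(e_1+e_j)\ge c$ for $1\le j\le d$. It follows that
\begin{equation}\label{eq-char}
|\E e^{i\theta\cdot Y}|\le e^{-c|\theta|^2}\qquad(\theta\in[-\pi,\pi]^d),
\end{equation}
and that the covariance matrix $\Sigma$ of $Y$ has all its eigenvalues in $[c,L^C]$. The mean $m=\E Y$ satisfies $H(m)\ge h_1$, so $1/\sqrt d\le|m|\le L^C$.

\begin{lem}\label{normal}
Near $h$, the set $W$ coincides with $\{h+\theta:\E e^{\theta\cdot Y}\le1\}$. In particular, every $x\ne0$ with $H(x)=N(x)$ is a positive multiple of $m$.
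\end{lem}

\begin{proof}[Proof of Lemma \ref{normal}]
Put $\Phi(\theta)=\E e^{\theta\cdot Y}$. It is analytic near $0$, with $\Phi(0)=1$ and $\nabla\Phi(0)=m\ne0$. For small $\theta$ consider the series $\sum_x\tau(x)e^{(h+\theta)\cdot x}$. The terms with $x\preceq0$ have a finite sum, since $H(x)\le0$ for these. By \eqref{eq-OZ} and \eqref{eq-tail}, the other terms have a finite sum if and only if $\Phi(\theta)<1$.

On the other hand, by \eqref{eq-norm} and the definition of $N$, the series converges if $h+\theta$ is in the interior of $W$ and diverges if $h+\theta\notin W$. Taking closures gives the first statement. If $H(x)=N(x)$, then $x$ is an outer normal to $W$ at $h$, which gives the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wulff}]
By Lemma \ref{normal}, the normal curvature of $\partial W$ at $h$ in a unit direction $v\perp m$ equals $\E(v\cdot Y)^2/|m|=v\cdot\Sigma v/|m|$. This lies in $[L^{-C},L^C]$, and $h\in\partial W$ was arbitrary.
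\end{proof}

The next lemma is the usual renewal estimate. We give the proof in order to track the constants.

\begin{lem}\label{green}
There are $a\in[L^{-C},L^C]$ and a constant $C_3$ such that the following holds. If $x$ is a positive multiple of $m$ with $|x|\ge L^{C_3}$, and $y\in\Z^d$ satisfies $|y-x|\le|x|^{1/8}$, then
\[
U(y)=a\,|x|^{-(d-1)/2}\bigl(1+O(L^C|x|^{-1/8})\bigr).
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{green}]
Put $\psi(\theta)=\E e^{i\theta\cdot(Y-m)}$ and $\psi_0(\theta)=e^{-\theta\cdot\Sigma\theta/2}$. On $[-\pi,\pi]^d$, Taylor's formula and \eqref{eq-tail} give $|\psi-\psi_0|\le L^C|\theta|^3$. By \eqref{eq-char},
\[
|\psi^k-\psi_0^k|\le L^Ck|\theta|^3e^{-c(k-1)|\theta|^2}.
\]
Let $g_k$ be the centred Gaussian density with covariance $k\Sigma$. Fourier inversion gives, for $k\ge2$,
\begin{equation}\label{eq-llt}
|\P(X_k=y)-g_k(y-km)|\le L^Ck^{-(d+1)/2}.
\end{equation}
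By \eqref{eq-tail} we also have $\E e^{\theta\cdot(Y-m)}\le\exp(L^C|\theta|^2)$ for $|\theta|\le L^{-C}$. Hence
\begin{equation}\label{eq-chern}
\P(|X_k-km|\ge t)\le2d\exp\bigl(-\min\{t^2/k,\,t\}/L^C\bigr).
\end{equation}

Write $x=nm$ with $n>0$ real, so that $L^{-C}|x|\le n\le C|x|$. Take $C_3$ large. If $|k-n|>n^{5/8}$, then $|y-km|\ge c|k-n|$. By \eqref{eq-chern}, these $k$ contribute at most $L^Cn\exp(-n^{1/4}/L^C)\le n^{-d}$ to $U(y)$.

For $|k-n|\le n^{5/8}$, the errors in \eqref{eq-llt} add up to at most $L^Cn^{-(d-1)/2-3/8}$. Put $\alpha=m\cdot\Sigma^{-1}m\in[L^{-C},L^C]$. For these $k$,
\[
\frac{(y-km)\cdot\Sigma^{-1}(y-km)}{k}=\frac{\alpha(k-n)^2}{n}+O(L^Cn^{-1/8}),
\]
and $k^{-d/2}=n^{-d/2}(1+O(n^{-3/8}))$. The sum of $e^{-\alpha(k-n)^2/(2n)}$ over these $k$ is $\sqrt{2\pi n/\alpha}+O(1)$. Therefore
\[
U(y)=(2\pi n)^{-(d-1)/2}(\alpha\det\Sigma)^{-1/2}\bigl(1+O(L^Cn^{-1/8})\bigr).
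\]
Substituting $n=|x|/|m|$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{far}]
Given a unit vector $u$, choose $h\in\partial W$ with $h\cdot u=N(u)$. After a lattice symmetry, the preceding results apply to $h$. Define $A(u)=a\sum_yB(y)$, which lies in $[L^{-C},L^C]$.

Let $x\in\Z^d$ have direction $u$ and $|x|\ge L^{C_0}$. By Lemma \ref{normal}, $x$ is a positive multiple of $m$. By \eqref{eq-tail}, if $C_0\geq C_3$ is large enough,
\[
J(x)e^{H(x)}+\sum_{|y|>|x|^{1/8}}B(y)\le|x|^{-d}.
\]
In \eqref{eq-OZ}, use $U\le1$ for $|y|>|x|^{1/8}$ and Lemma \ref{green} for the other $y$. Since $H(x)=N(x)$, this gives $\Psi(x)=A(u)+O(L^C|x|^{-1/8})$.
\end{proof}

\subsection{Topological approach}\label{s-top}

The local limit theorem gives no information at distances below $L^{C_0}$. There we use the following fact, which plays the part that the consequence of Brouwer's theorem plays in \cite{BD20}.

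\begin{lem}[see \cite{HR65,B92}]\label{topo}
Let $\gamma:[0,1]\to\R^d$ be continuous. There are times $0=t_0\le t_1\le\dots\le t_{d+1}=1$ and a set $S\subset\{1,\dots,d+1\}$ such that
\[
\sum_{i\in S}\bigl(\gamma(t_i)-\gamma(t_{i-1})\bigr)=\tfrac12\bigl(\gamma(1)-\gamma(0)\bigr).
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{topo}]
For $u$ in the unit sphere of $\R^{d+1}$, put $t_i=u_1^2+\dots+u_i^2$ and
\[
f(u)=\sum_{i=1}^{d+1}\operatorname{sign}(u_i)\bigl(\gamma(t_i)-\gamma(t_{i-1})\bigr)\in\R^d .
\]
The map $f$ is odd. It is continuous, because the $i$th increment vanishes when $u_i=0$. By the Borsuk--Ulam theorem it has a zero $u$. Take $S=\{i:u_i>0\}$.
\end{proof}

\begin{lem}\label{double}
For all $x\in\Z^d\setminus\{0\}$, \ $\tau(2x)\le(L|x|)^C\,\tau(x)^2$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{double}]
Call a sequence $0=z_0,z_1,\dots,z_d,z_{d+1}=2x$ in $\Z^d$ {\em balanced} if, for some $S\subset\{1,\dots,d+1\}$, the sum $\sum_{i\in S}(z_i-z_{i-1})$ is within graph distance $d$ of $x$. The same then holds for the complement of $S$. Applying FKG to each of the two groups gives
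\begin{equation}\label{eq-bal}
\prod_{i=1}^{d+1}\tau(z_i-z_{i-1})\le p^{-2d}\,\tau(x)^2 .
\end{equation}

If $0\leftrightarrow2x$, apply Lemma \ref{topo} to an open self-avoiding path from $0$ to $2x$, viewed as a curve. Let $z_i$ be the last vertex visited at or before time $t_i$. Each of the $d$ interior points has moved by at most one edge, so the sequence is balanced. The connections $z_{i-1}\leftrightarrow z_i$ occur disjointly.

By \eqref{eq-norm} and \eqref{eq-sums}, the probability that $C(0)$ contains a vertex $z$ with $N(z)>\rho$ is at most $L^Ce^{-\rho/2}$. Since $\tau(2x)\ge p^{2\sqrt d|x|}$, this is at most $\tau(2x)/2$ for $\rho=C(|x|+\log L)$. Outside that event there are at most $V(\rho)^d\le(L|x|)^C$ possible sequences. BK and \eqref{eq-bal} now give
\[
\tau(2x)/2\le(L|x|)^C\,p^{-2d}\,\tau(x)^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{near}]
Put $b_k=-2^{-k}\log\tau(2^kx)$, so that $b_k\to N(x)$. By Lemma \ref{double},
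\[
b_{k+1}\ge b_k-C\,2^{-k-1}\log(2^kL|x|).
\]
Summing over $k\ge0$ gives $N(x)\ge-\log\tau(x)-C\log(2L|x|)$. Since $L|x|\geq2$, this is the claim.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{main}}

Let $A_p=A$ be the function from Proposition \ref{far}. Choose $C_4\ge C_0$ so large that the error in that proposition is at most $A(x/|x|)/2$ whenever $|x|\ge L^{C_4}$. For such $x$, both parts of \eqref{eq-main} follow.

If $1\le|x|<L^{C_4}$, then Proposition \ref{near} and \eqref{eq-norm} give
\[
L^{-C}\le(L|x|)^{-C'}\le\Psi(x)\le|x|^{(d-1)/2}\le L^C
\]
for suitable constants $C'$ and $C$. This is the first part of \eqref{eq-main}. The second part follows after enlarging $C$, because $\Psi(x)$, $A(x/|x|)$ and $|x|$ are all at most $L^C$. \qed

\end{document}
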